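# Supersymmetry and Hanlon's conjecture for the Heisenberg Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cohomology of the truncated current algebra $\mathfrak h\otimes\mathbb C[t]/(t^L)$ of a Heisenberg Lie algebra $\mathfrak h$ is the space of zero-energy states of a supersymmetric fermion chain. For Heisenberg algebras of every dimension and for every $L$, this space is shown to be isomorphic to the $L$-th tensor power of the cohomology of $\mathfrak h$, as conjectured by Hanlon. The supercharge is embedded into a family whose generic members describe decoupled sites. A differential operator in the deformation parameters that commutes with the supercharge is constructed. One of its commutation relations prevents the appearance of additional zero-energy states when the parameters coincide.

## 1 Introduction

Let $\mathfrak g$ be a finite-dimensional complex Lie algebra. Its truncated current algebra $\mathfrak g_L=\mathfrak g\otimes\mathbb C[t]/(t^L)$ is a degeneration of the direct sum of $L$ copies of $\mathfrak g$. Hence its cohomology is at least as large as that of the direct sum. One says that $\mathfrak g$ has *property M* if, for all $L$,

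$$H^\bullet(\mathfrak g_L)\simeq H^\bullet(\mathfrak g)^{\otimes L}\tag{1.1}$$

as graded vector spaces. Hanlon was led to this property by the Macdonald constant-term identities. He conjectured it for semisimple Lie algebras and for certain nilpotent ones, among them the Heisenberg algebras [1, 2].

The semisimple case is part of the strong Macdonald conjecture, proved by Fishel, Grojnowski and Teleman [3]. Kumar found counterexamples among the algebras of strictly upper-triangular matrices [4]. To our knowledge, the Heisenberg case has remained open.

In this article, we study the Heisenberg algebra $\mathfrak h$ of arbitrary dimension $2m+1$. The problem is easily stated for $m=1$. The cochains of $\mathfrak h_L$ form the exterior algebra on $e_k,f_k,\zeta_k$, $0\leqslant k<L$, and the differential is

$$\mathfrak Q=\sum_{i+j<L}e_if_j\frac{\partial}{\partial\zeta_{i+j}}.\tag{1.2}$$

The conjecture predicts a cohomology of dimension $6^L$, whose part of degree $b$ in the $\zeta_k$ has dimension $\binom Lb3^L$. Adin and Athanasiadis obtained partial results on the spectrum of the associated Laplacian [5]. The strongest result for general $L$ that we know of is due to Hanlon and Wachs, who proved the prediction for $b=0$ and $b=L$ [6].

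Here, we prove (1.1) for every Heisenberg algebra and every $L$, in a form that keeps track of $b$ and of the action of the symplectic group. In particular,

$$\dim H^\bullet(\mathfrak h_L)=\binom{2m+2}{m+1}^L .\tag{1.3}$$

Our approach resembles the treatment of open spin chains by Hagendorf and Liénardy [7]. Their local supercharge is, up to a rescaling, the transpose of a truncated polynomial multiplication. They deform it by a parameter $y$. For $y\neq0$ they find a basis on which it acts by $\xi\mapsto\xi\otimes\xi$, and this makes the cohomology explicit. They then treat $y=0$ by induction on the length.

The operator (1.2) is built from the same kind of multiplication, and our proof has a similar outline. The difference lies at $y=0$. In [7] the cohomology jumps at this point, whereas we have to show that it does not. The deformation alone gives only the known lower bound.

To exclude a jump, we let a differential operator act on the local cohomology of the deformed family. This step is modelled on the way in which Etingof, Gorsky and Losev prove that certain Cherednik modules are Cohen–Macaulay [8]. The commutation relation that we use resembles those of Guay's deformed double current algebras [9]. We derive it directly and need no result from these two works.

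We proceed in three steps. In Section 2, we introduce the supercharge and solve the single-site problem. In Section 3, we deform the supercharge and construct its symmetries. In Section 4, we determine the zero-energy states. Section 5 contains concluding remarks.

## 2 Supercharges for Heisenberg algebras

In this section, we write the cochain complexes of $\mathfrak h$ and $\mathfrak h_L$ in terms of fermions. We fix $m\geqslant1$. Greek indices run from $1$ to $2m$ and are summed when repeated. We write $[\,\cdot\,,\cdot\,]$ for commutators and $\{\cdot\,,\cdot\}$ for anticommutators.

**A single site.** The cochains of $\mathfrak h$ form the exterior algebra on $c^1,\dots,c^{2m},z$. We identify the generators with multiplication operators, and set $\bar c_\alpha=\partial/\partial c^\alpha$ and $\bar z=\partial/\partial z$. Furthermore, we define

$$\omega=\sum_{a=1}^mc^ac^{a+m},\qquad \bar\omega=\sum_{a=1}^m\bar c_{a+m}\bar c_a,\qquad N=c^\alpha\bar c_\alpha,\qquad \nu=z\bar z .$$

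The Chevalley–Eilenberg differential is the *local supercharge*

$$\mathfrak q=\omega\bar z .$$

For two families of anticommuting generators, we use the symmetric pairing

$$\langle u,v\rangle=\sum_{a=1}^m(u^av^{a+m}+v^au^{a+m}).$$

We set $\tilde c_a=c^{a+m}$ and $\tilde c_{a+m}=-c^a$ for $a=1,\dots,m$. Then $\omega=\frac12\langle c,c\rangle$ and $\langle u,c\rangle=u^\alpha\tilde c_\alpha$. The canonical anticommutation relations give

$$[\omega,\bar\omega]=N-m,\qquad[\bar c_\alpha,\omega]=\tilde c_\alpha,\qquad\tilde c_\alpha[\bar\omega,c^\alpha]=N.\tag{2.1}$$

We need two more operators:

$$\mu=N+2\nu-m-1,\qquad\kappa_\alpha=\mu\,\bar c_\alpha+\tilde c_\alpha\bar\omega .$$

The second is a fermionic version of the Bargmann–Todorov operator on a quadratic cone [10].

**Lemma 2.1.** *We have*

$$[\mu,\mathfrak q]=0,\qquad[\mathfrak q,\bar\omega]=(\mu+1)\bar z,\qquad\{\mathfrak q,\kappa_\alpha\}=0,\qquad\{c^\alpha,\kappa_\alpha\}=2m\mu .$$

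*Proof.* The first identity holds because $\mathfrak q$ raises $N$ by two and lowers $\nu$ by one. Since $\nu\bar z=0$, we have $(\mu+1)\bar z=(N-m)\bar z$, and the second follows from (2.1). For the third, we add

$$\{\mathfrak q,\mu\bar c_\alpha\}=\mu\,\tilde c_\alpha\bar z=\tilde c_\alpha(\mu+1)\bar z\quad\text{and}\quad\{\mathfrak q,\tilde c_\alpha\bar\omega\}=-\tilde c_\alpha[\mathfrak q,\bar\omega].$$

For the last, we add

$$\{c^\alpha,\mu\bar c_\alpha\}=(\mu-1)N+\mu(2m-N)\quad\text{and}\quad\{c^\alpha,\tilde c_\alpha\bar\omega\}=\tilde c_\alpha[\bar\omega,c^\alpha]=N.\qquad\square$$

**Single-site cohomology.** The cohomology $\mathcal H(\mathfrak q)=\ker\mathfrak q/\operatorname{im}\mathfrak q$ equals $\operatorname{coker}\omega\oplus z\ker\omega$, where $\omega$ acts on the exterior algebra of the $c^\alpha$. The operators $\omega,\bar\omega,N-m$ span a copy of $\mathfrak{sl}_2$. Its representation theory gives the known generating function [11]

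$$\pi_m(u,v)=\sum_{k=0}^m\left[\binom{2m}{k}-\binom{2m}{k-2}\right]\left(u^k+u^{2m-k}v\right),\tag{2.2}$$

where $u$ and $v$ record the values of $N$ and $\nu$. In particular, $\pi_m(1,1)=\binom{2m+2}{m+1}$.

**Supercharge and Hamiltonian.** Let $F$ be the exterior algebra on $\psi^\alpha_k$ and $\zeta_k$, $0\leqslant k<L$. The differential of $\mathfrak h_L$ is the supercharge

$$\mathfrak Q=\frac12\sum_{i+j<L}\langle\psi_i,\psi_j\rangle\frac{\partial}{\partial\zeta_{i+j}} .\tag{2.3}$$

We declare the monomials of $F$ to be orthonormal and define the Hamiltonian $H=\{\mathfrak Q,\mathfrak Q^\dagger\}$. Its space of zero-energy states is isomorphic to $\mathcal H(\mathfrak Q)=H^\bullet(\mathfrak h_L)$ [12].

A monomial has *bidegree* $(a,b)$ if it contains $a$ factors $\psi$ and $b$ factors $\zeta$. Its cochain degree is $a+b$. The supercharge has bidegree $(2,-1)$ and commutes with the action of $\mathrm{Sp}(2m)$ on the Greek indices. Thus $\mathcal H(\mathfrak Q)$ is a bigraded $\mathrm{Sp}(2m)$-module.

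## 3 Deformed supercharges and their symmetries

In Section 3.1, we replace $t^L$ by an arbitrary monic polynomial and find a basis in which the sites decouple. In Section 3.2, we use this basis to construct symmetries that remain regular when roots coincide. In Section 3.3, we compute the commutator on which our main result rests.

### 3.1 A multi-parameter deformation

Let $p(t)=\prod_{j=1}^L(t-y_j)$, $\psi(t)=\sum_k\psi_kt^k$ and $\zeta(t)=\sum_k\zeta_kt^k$. Division with remainder gives

$$\tfrac12\langle\psi(t),\psi(t)\rangle=g(t)p(t)+r(t),\qquad r(t)=\sum_{k=0}^{L-1}r_kt^k .\tag{3.1}$$

The coefficients of $g$ and $r$ are quadratic in the $\psi_k^\alpha$ and are symmetric polynomials in the $y_j$. The differential of $\mathfrak h\otimes\mathbb C[t]/(p)$ is

$$\mathfrak Q_p=\sum_{k=0}^{L-1}r_k\frac{\partial}{\partial\zeta_k}.$$

It satisfies $\{\mathfrak Q_p,\zeta(t)\}=r(t)$, and reduces to (2.3) for $p=t^L$.

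In the rest of this section, the $y_j$ are indeterminates and we compute in $\mathbb C(y)\otimes F$. The symmetric group $S_L$ and the derivatives $\partial_j=\partial/\partial y_j$ act on the first factor only. Primes denote derivatives with respect to $t$.

**Site operators.** We introduce

$$w_j=p'(y_j),\qquad\ell_j(t)=\frac{p(t)}{w_j(t-y_j)}=\sum_k\ell_{jk}t^k,$$

so that $\ell_j(y_i)=\delta_{ij}$. The operators

$$c_j^\alpha=\psi^\alpha(y_j),\qquad z_j=\zeta(y_j),\qquad\bar c_{j\alpha}=\sum_k\ell_{jk}\frac\partial{\partial\psi_k^\alpha},\qquad\bar z_j=\sum_k\ell_{jk}\frac\partial{\partial\zeta_k}$$

obey the canonical anticommutation relations of $L$ independent sites. We write $\omega_j,\mu_j,\kappa_{j\alpha},\dots$ for the operators of Section 2 at site $j$. Lagrange interpolation yields

$$\psi(t)=\sum_j\ell_j(t)c_j,\qquad\zeta(t)=\sum_j\ell_j(t)z_j,\qquad r(t)=\sum_j\ell_j(t)\omega_j .\tag{3.2}$$

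The last formula shows that the sites decouple:

$$\mathfrak Q_p=\sum_{j=1}^L\mathfrak q_j .\tag{3.3}$$

The evaluations at the roots play the role of the special basis vectors of [7].

**Regularity.** The annihilation operators have poles at coinciding roots, but $w_j\bar c_{j\alpha}$ and $w_j\bar z_j$ have polynomial coefficients. We call an operator *regular* if it preserves the subspace

$$\mathcal C=\mathbb C[y]^{S_L}\otimes F .$$

**Lemma 3.1.** *Let $O_1,\dots,O_L$ be operators with $\sigma O_j\sigma^{-1}=O_{\sigma(j)}$ for all $\sigma\in S_L$. If each $w_jO_j$ preserves $\mathbb C[y]\otimes F$, then $\sum_jO_j$ is regular.*

*Proof.* For $x\in\mathcal C$, the vector $\sum_jO_jx$ is symmetric. Its product with $\prod_{i<j}(y_i-y_j)$ is polynomial and antisymmetric, and is therefore divisible by $\prod_{i<j}(y_i-y_j)$. $\square$

### 3.2 Symmetry operators

We start with operators that contain no derivative in the parameters:

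$$M=\sum_j\mu_j,\quad Y=\sum_jy_j\mu_j,\quad P^\alpha=\sum_j\frac{c_j^\alpha}{w_j},\quad K_\alpha=\sum_jw_j\kappa_{j\alpha},\quad B=\sum_jw_j\bar\omega_j .$$

Each term of $\mu_j$ contains at most one annihilation operator, and each term of $\kappa_{j\alpha}$ and $\bar\omega_j$ at most two. Hence all these operators are regular by Lemma 3.1. Comparing leading coefficients in (3.2), we find $P^\alpha=\psi^\alpha_{L-1}$.

The operator $M$ does not depend on $y$. It acts in bidegree $(a,b)$ by the integer $a+2b-L(m+1)$, which we call the *charge*. The charge is preserved by $Y$, raised by one by $P^\alpha$, and lowered by one by $K_\alpha$. Odd operators at different sites anticommute, so Lemma 2.1 and (3.3) give

$$[\mathfrak Q_p,M]=[\mathfrak Q_p,Y]=\{\mathfrak Q_p,P^\alpha\}=\{\mathfrak Q_p,K_\alpha\}=0,\qquad\{P^\alpha,K_\alpha\}=2mM .\tag{3.4}$$

**A differential operator.** We abbreviate $G_j=w_jg(y_j)$ and define

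$$D_0=\sum_j\Big(\mu_j\partial_j+G_j\bar\omega_j+\zeta'(y_j)\bar z_j\Big),\tag{3.5}$$

$$\nabla_j=\partial_j-\psi'^{\alpha}(y_j)\bar c_{j\alpha}-\zeta'(y_j)\bar z_j,\qquad D=D_0-\frac ML\sum_j\nabla_j .\tag{3.6}$$

The operator $\nabla_j$ commutes with all $c_i^\alpha$ and $z_i$ and annihilates $1\in F$. Thus it simply differentiates the coefficients of a vector in the basis of monomials in the $c_i^\alpha,z_i$. In particular, it commutes with all site operators.

**Proposition 3.2.** *The operator $D$ is regular. It commutes with $M$, with $e_1=y_1+\dots+y_L$ and with $\mathfrak Q_p$. For every symmetric polynomial $f$, the operator $[D,f]$ is $\mathbb C[y]^{S_L}$-linear.*

*Proof.* Regularity follows from Lemma 3.1. Every term of $D$ preserves the bidegree, so $[D,M]=0$. Moreover,

$$[D,f]=\sum_j\Big(\mu_j-\frac ML\Big)\frac{\partial f}{\partial y_j}.$$

This operator is linear over the symmetric polynomials, and it vanishes for $f=e_1$.

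By (3.3), each $\nabla_j$ commutes with $\mathfrak Q_p$. It remains to show that $D_0$ does. We differentiate (3.1) with respect to $y_j$ at fixed $t$, use $\partial_jp=-w_j\ell_j$, and then set $t=y_i$. This gives $(\partial_jr)(y_i)=\delta_{ij}G_j$, and therefore

$$[\partial_j,\mathfrak Q_p]=G_j\bar z_j .$$

Both $\mu_j$ and $G_j$ commute with $\mathfrak Q_p$. Using Lemma 2.1, we obtain for the three terms of (3.5)

$$\begin{aligned}
[\mu_j\partial_j,\mathfrak Q_p]&=\mu_jG_j\bar z_j=[N_j,G_j]\bar z_j+G_j\mu_j\bar z_j,\\
[G_j\bar\omega_j,\mathfrak Q_p]&=-G_j(\mu_j+1)\bar z_j,\\
[\zeta'(y_j)\bar z_j,\mathfrak Q_p]&=-r'(y_j)\bar z_j .
\end{aligned}$$

Their sum vanishes provided that

$$[N_j,G_j]=G_j+r'(y_j).\tag{3.7}$$

By (3.2), we have $[N_j,\psi(t)]=\ell_j(t)c_j$ and $[N_j,r(t)]=\ell_j(t)\langle c_j,c_j\rangle$. The commutator of $N_j$ with (3.1) therefore reads

$$p(t)[N_j,g(t)]=\ell_j(t)\langle c_j,\psi(t)-c_j\rangle .$$

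Its $t$-derivative at $t=y_j$ is $[N_j,G_j]=\langle c_j,\psi'(y_j)\rangle$. The $t$-derivative of (3.1) at the same point is $\langle c_j,\psi'(y_j)\rangle=G_j+r'(y_j)$. This proves (3.7). $\square$

### 3.3 A commutation relation

We write $\eta=\zeta_{L-1}=\sum_jz_j/w_j$ and $\rho=r_{L-1}$, so that $\{\mathfrak Q_p,\eta\}=\rho$.

**Proposition 3.3.** *We have*

$$[D,Y]+2\{\mathfrak Q_p,\eta B\}=P^\alpha K_\alpha-\frac1L(M-L)\big(M+L(m+1)\big)\tag{3.8a}$$

*and, equivalently,*

$$[D,Y]+2\{\mathfrak Q_p,\eta B\}=-K_\alpha P^\alpha-\frac1L(M+L)\big(M-L(m+1)\big).\tag{3.8b}$$

*Proof.* From (3.2) and $(t-y_j)\ell_j(t)=p(t)/w_j$, we find

$$\begin{aligned}[Y,\psi(t)]&=t\psi(t)-p(t)P,\\ [Y,\zeta(t)]&=2t\zeta(t)-2p(t)\eta,\\ [Y,r(t)]&=2tr(t)-2p(t)\rho .\end{aligned}\tag{3.9}$$

Combining these relations with (3.1) gives

$$[Y,g(t)]=2tg(t)-\langle P,\psi(t)\rangle+2\rho .\tag{3.10}$$

We treat the three terms of (3.5) in turn.

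*(i)* The operator $Y+(m+1)e_1$ is the even derivation of the exterior algebra whose action on the generators is given by the first two lines of (3.9). Its derivative with respect to $y_j$ is the derivation that sends $\psi(t)$ to $w_j\ell_j(t)P$ and $\zeta(t)$ to $2w_j\ell_j(t)\eta$. Hence

$$[\partial_j,Y]=-(m+1)+w_jP^\alpha\bar c_{j\alpha}+2w_j\eta\bar z_j .$$

We multiply on the left by $\mu_j$, which commutes with $Y$. Using $w_j[\mu_j,P^\alpha]=c_j^\alpha$ and $w_j[\mu_j,\eta]=2z_j$, we obtain

$$[\mu_j\partial_j,Y]=-(m+1)\mu_j+N_j+4\nu_j+w_jP^\alpha\mu_j\bar c_{j\alpha}+2w_j\eta\,\mu_j\bar z_j .$$

*(ii)* From (3.10) at $t=y_j$ and $[Y,\bar\omega_j]=-2y_j\bar\omega_j$, we obtain

$$[G_j\bar\omega_j,Y]=w_j\big(P^\alpha\tilde c_{j\alpha}-2\rho\big)\bar\omega_j .$$

*(iii)* From (3.9), we have $[Y,\zeta'(y_j)]=2y_j\zeta'(y_j)+2z_j-2w_j\eta$. Since $[Y,\bar z_j]=-2y_j\bar z_j$, it follows that

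$$[\zeta'(y_j)\bar z_j,Y]=-2\nu_j+2w_j\eta\bar z_j .$$

We add the three results and sum over $j$. With $N_j+2\nu_j=\mu_j+m+1$ and $(\mu_j+1)\bar z_j=[\mathfrak Q_p,\bar\omega_j]$, this gives

$$[D_0,Y]=P^\alpha K_\alpha-mM+L(m+1)+2\eta[\mathfrak Q_p,B]-2\rho B .$$

The last two terms equal $-2\{\mathfrak Q_p,\eta B\}$. Finally, $[\nabla_j,Y]=\mu_j$ implies $[D,Y]=[D_0,Y]-M^2/L$. This yields (3.8a). The form (3.8b) follows from $\{P^\alpha,K_\alpha\}=2mM$. $\square$

**Example.** Let $L=2$, $y_2=-y_1$ and $s=y_1^2$, and consider the states $\psi_0^\alpha,\psi_1^\alpha$. They have charge $M=-2m-1$, and $Y\psi_0=s\psi_1$, $Y\psi_1=\psi_0$. On their span over $\mathbb C[s]$, we have $D=Y\partial_s+\frac M2\tau$, where $\tau\psi_0=\psi_1$ and $\tau\psi_1=0$. Both sides of (3.8a) are diagonal, with eigenvalues $m+\frac32$ and $-m-\frac12$.

## 4 Zero-energy states

We now compute the cohomology of $\mathfrak Q_p$ for complex values of the parameters. In Section 4.1, we reduce the case of several distinct roots to shorter chains. In Section 4.2, we treat the point where all roots coincide.

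### 4.1 The case of several distinct roots

**Lemma 4.1.** *If $p=p_1p_2$ with coprime monic polynomials $p_1,p_2$, then $\mathcal H(\mathfrak Q_p)\simeq\mathcal H(\mathfrak Q_{p_1})\otimes\mathcal H(\mathfrak Q_{p_2})$ as bigraded $\mathrm{Sp}(2m)$-modules.*

*Proof.* By the Chinese remainder theorem, the Lie algebra $\mathfrak h\otimes\mathbb C[t]/(p)$ is the direct sum of those associated with $p_1$ and $p_2$. Its cochain complex is the tensor product of theirs, compatibly with the bidegree and the group action. The claim follows from the Künneth formula. $\square$

In particular, $\mathcal H(\mathfrak Q_p)\simeq\mathcal H(\mathfrak q)^{\otimes L}$ if all roots of $p$ are simple.

### 4.2 The case of coinciding roots

Our main result states that this isomorphism survives every degeneration of $p$.

**Theorem 4.2.** *Let $m,L\geqslant1$, and let $\mathfrak h$ be the Heisenberg Lie algebra of dimension $2m+1$. For every monic polynomial $p$ of degree $L$, and in particular for $p=t^L$, there is an isomorphism of bigraded $\mathrm{Sp}(2m)$-modules*

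$$H^\bullet\big(\mathfrak h\otimes\mathbb C[t]/(p)\big)\simeq H^\bullet(\mathfrak h)^{\otimes L}.$$

The theorem implies that every Heisenberg algebra has property M. The generating function of the zero-energy states of $H$ by bidegree is $\pi_m(u,v)^L$, with $\pi_m$ as in (2.2), and (1.3) follows. For $m=1$, this generating function is

$$(1+2u+2uv+u^2v)^L .$$

At $u=1$, the coefficient of $v^b$ is $\binom Lb3^L$. The cases $b=0$ and $b=L$ are those of [6].

The proof is by induction on $L$ and uses three lemmas. For $L=1$ there is nothing to prove. From now on, we fix $L\geqslant2$ and assume the theorem for all polynomials of smaller degree. By Lemma 4.1, it then holds for every $p$ of degree $L$ with at least two distinct roots.

**Cohomology of the family.** We restrict to polynomials whose roots sum to zero. They are parameterised by the spectrum of

$$S=\mathbb C[y]^{S_L}/(e_1)=\mathbb C[e_2,\dots,e_L],$$

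where the $e_k$ are the elementary symmetric polynomials. This ring has dimension $d=L-1\geqslant1$. Its maximal ideal $\mathfrak m=(e_2,\dots,e_L)$ corresponds to $p=t^L$. Every other closed point corresponds to a polynomial with at least two distinct roots.

The supercharge acts on $\mathcal C/e_1\mathcal C=S\otimes F$. We denote its cohomology by $\mathcal N$. This is a finitely generated $S$-module, graded by the bidegree and by the weights of a maximal torus of $\mathrm{Sp}(2m)$. Our aim is to show that $\mathcal N$ is free at $\mathfrak m$.

We use three standard facts about the local cohomology $H^i_{\mathfrak m}(\mathcal N)$ of a finitely generated $S$-module [13, Section 3.5 and Theorem 1.3.3]:

1. It is the cohomology of the Čech complex, whose terms are sums of localisations of $\mathcal N$ at products of $e_2,\dots,e_L$.
2. It is Matlis dual to $\operatorname{Ext}^{d-i}_{S_{\mathfrak m}}(\mathcal N_{\mathfrak m},S_{\mathfrak m})$.
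3. It vanishes for all $i<d$ if and only if $\mathcal N_{\mathfrak m}$ is free over $S_{\mathfrak m}$.

**Lemma 4.3.** *For $i<d$, the vector space $\mathcal E^i=H^i_{\mathfrak m}(\mathcal N)$ is finite-dimensional.*

*Proof.* At each closed point other than $\mathfrak m$, the cohomology of $\mathfrak Q_p$ has dimension $\pi_m(1,1)^L$. Hence the matrix $\mathfrak Q_p$ has the same rank, $\frac12\big(\dim F-\pi_m(1,1)^L\big)$, at all these points. As $S$ is reduced, the cokernel and the image of $\mathfrak Q_p$ are locally free away from $\mathfrak m$. The exact sequence

$$0\to\mathcal N\to\operatorname{coker}\mathfrak Q_p\to\operatorname{im}\mathfrak Q_p\to0$$

shows that the same holds for $\mathcal N$. For $i<d$, the module $\operatorname{Ext}_S^{d-i}(\mathcal N,S)$ is thus supported at $\mathfrak m$ and has finite length. We conclude by fact 2. $\square$

**Lemma 4.4.** *The operators $M,Y,P^\alpha,K_\alpha$ and $D$ act on each $\mathcal E^i$. They satisfy*

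$$[D,Y]=P^\alpha K_\alpha-\frac{(M-L)(M+L(m+1))}L=-K_\alpha P^\alpha-\frac{(M+L)(M-L(m+1))}L .\tag{4.1}$$

*The operators $D$ and $Y$ preserve the charge, $P^\alpha$ raises it by one, and $K_\alpha$ lowers it by one.*

*Proof.* All these operators are regular, commute with $e_1$, and commute or anticommute with $\mathfrak Q_p$. They therefore act on $\mathcal N$. Since $\eta B$ is regular and commutes with $e_1$, the term $\{\mathfrak Q_p,\eta B\}$ in (3.8) acts on $\mathcal N$ by zero. Thus (4.1) holds on $\mathcal N$.

The operators $M,Y,P^\alpha,K_\alpha$ are $S$-linear and extend to every localisation of $\mathcal N$. By Proposition 3.2, the map $f\mapsto[D,f]$ is a derivation from $S$ to $\operatorname{End}_S(\mathcal N)$. Hence the quotient rule

$$D\left(\frac xf\right)=\frac{Dx}f-\frac{[D,f]x}{f^2}$$

gives a well-defined extension of $D$ that is compatible with further localisation. Each $[D,f]$ is a combination of the $\mu_j$ and so commutes with $Y$. It follows that $[D,Y](x/f)=([D,Y]x)/f$.

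Consequently, all the operators act on the Čech complex, commute with its differential and satisfy (4.1) there. By fact 1, the same relations hold on $\mathcal E^i$. The statements about the charge are inherited from $\mathcal C$. $\square$

**Lemma 4.5.** *For $i<d$, we have $\mathcal E^i=0$.*

*Proof.* Suppose that $\mathcal E^i\neq0$. By Lemma 4.3, it is the direct sum of finitely many finite-dimensional eigenspaces of $M$. Let $M_-\leqslant M_+$ be the smallest and the largest eigenvalue.

On the eigenspace of $M_-$, every $K_\alpha$ vanishes. By (4.1), the commutator $[D,Y]$ acts there as the scalar

$$-\frac1L(M_--L)\big(M_-+L(m+1)\big).$$

Both $D$ and $Y$ preserve this eigenspace, so their commutator has trace zero on it. Hence the scalar vanishes. The same argument applies to the eigenspace of $M_+$, on which every $P^\alpha$ vanishes. We conclude that

$$M_-\in\{L,\,-L(m+1)\},\qquad M_+\in\{-L,\,L(m+1)\}.$$

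The subspace of $F$ with charge $-L(m+1)$ is spanned by $1$. The subspace with charge $L(m+1)$ is spanned by the product of all generators. The supercharge annihilates both vectors and preserves the charge. Hence the corresponding summands of $\mathcal N$ are isomorphic to $S$. By fact 3, they do not contribute to $\mathcal E^i$.

The only remaining possibility is $M_-=L$ and $M_+=-L$. This contradicts $M_-\leqslant M_+$. $\square$

We can now complete the induction.

*Proof of Theorem 4.2.* By Lemma 4.5 and fact 3, the module $\mathcal N_{\mathfrak m}$ is free. So are its graded components, which are direct summands.

Thus $S_{\mathfrak m}\otimes F$ is a bounded complex of finite free modules with free cohomology. Such a complex splits. Indeed, its last cokernel is free, so the boundaries in the last term form a direct summand. The cycles in the preceding term then form a free direct summand, and the argument can be repeated. Hence the cohomology commutes with specialisation:

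$$\mathcal H(\mathfrak Q_{t^L})\simeq\mathcal N/\mathfrak m\mathcal N .$$

In each bidegree and each torus weight, the dimension of this space is the generic rank of the corresponding component of $\mathcal N$. We may compute this rank at a general polynomial with simple roots, where Lemma 4.1 gives $\mathcal H(\mathfrak q)^{\otimes L}$. Finite-dimensional $\mathrm{Sp}(2m)$-modules with equal characters are isomorphic, so the theorem holds for $p=t^L$.

The substitution $t\mapsto t-a$ extends it to $p=(t-a)^L$. All other polynomials of degree $L$ are covered by Lemma 4.1 and the induction hypothesis. $\square$

## 5 Conclusion

We have proved Hanlon's conjecture for all Heisenberg Lie algebras. We deformed the supercharge until its sites decouple and then returned to the undeformed point by induction on the length. Any additional zero-energy state at that point would give a non-zero finite-dimensional representation of the relation (4.1). The lowest and highest charges of such a representation are incompatible.

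Two questions are left open. First, the supercharge (2.3) also preserves the grading by powers of $t$. The deformation breaks this grading, so our theorem does not determine how the zero-energy states are distributed with respect to it. Second, property M fails for some nilpotent Lie algebras [4]. It would be interesting to know which of them admit an operator like (3.6), and whether its commutation relations locate the additional cohomology when it occurs.
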